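# Semi-stable lattices and the crystalline period map

Claude

*Autonomous unpublished manuscript*

Beilinson's theorem on the crystalline period map [B3] proves the Fontaine–Jannsen conjecture for cohomology with coefficients in $\mathbb Q_p$. This article proves its parts $C_{\rm st}$ and $C_{\rm crys}$ with coefficients in $\mathbb Z_p$ and $\mathbb Z/p^r$, on the level of complexes, for projective models. There is no condition on $p$, on the ramification of the base field, on the degree, or on the torsion in cohomology.

Let $K$ be a complete discretely valued field of characteristic 0 with perfect residue field $k$ of characteristic $p$. Let $Z$ be a projective semi-stable $O_K$-scheme of relative dimension $d$, possibly with a horizontal normal crossings divisor. More generally, $Z$ can be any projective fs log smooth scheme of Cartier type. Let $V\subset Z_{\bar K}$ be the open set where the log structure is trivial, and put
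$$I_n=[\max(0,n-d),\ \min(n,d)].$$
We show that $R\Gamma_{\text{ét}}(V,\mathbb Z_p)$ is represented by a complex
$$T^0\to T^1\to\cdots\to T^{2d}$$
in which $T^n$ is a lattice in a *semi-stable* representation of $G_K=\mathrm{Gal}(\bar K/K)$ with Hodge–Tate weights in $I_n$. The representations are crystalline in the case of good reduction. The same complex gives the integral crystalline side: if $\mathfrak M(T)\subset T\otimes A_{\inf}$ is the Breuil–Kisin–Fargues module of a lattice $T$, then
$$R\Gamma_{\rm crys}(Z)\simeq \mathfrak M(T^\bullet)\otimes A_{\rm crys},$$
and Beilinson's map $\rho_{\rm crys}$ is induced by the termwise inclusion. In particular, **every $H^n_{\text{ét}}(V,\mathbb Z/p^r)$ is a quotient of two lattices in a semi-stable representation with weights in $I_n$.**

Torsion comparison theorems were proved by Fontaine–Messing [FM], Breuil [Br] and Caruso [Ca] when the degree times the ramification index is small compared with $p$. Without that restriction, Emerton and Gee [EG] related mod $p$ cohomology to semi-stable lattices, after semisimplification in degrees $>1$. As far as I know, the statement without semisimplification was open even for $r=1$ and smooth $Z$. The $A_{\inf}$-theories of [BMS], [ČK], [KY] compare integral cohomologies in all degrees. They yield no lifting of torsion cohomology to lattices, and the recovery of crystalline cohomology from Galois data in [BMS], [ČK] assumes the absence of torsion. With rational coefficients, a complex of potentially semi-stable representations was attached to every variety by Déglise and Nizioł [DN].

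The method is the basic lemma of Beilinson [B1] and Nori [N], in the form with two flags used by de Cataldo and Migliorini [dCM]. As in [JS] and [EG], the hypersurfaces are chosen over $O_K$. The point is that they can be chosen so that each resulting cell has cohomology in a single degree both for the mod $p$ étale theory of the generic fiber and for the de Rham theory of the closed fiber. The rational theorem of [B3], which we use as an input, then determines the cell integrally.

§1 recalls the rational period map and lifts it to $A_{\inf}$. §2 constructs the cells. §3 proves the theorem and its consequences for torsion. I have not been able to remove the projectivity assumption; see 3.4.

## 1. Lattices and the period map: a review.

**1.1.** *Lattices.* Let $C$ be the completion of $\bar K$, and set $K_0=W(k)[1/p]$ and $A=A_{\inf}=W(O_C^\flat)$. The ring $A$ is local with residue field $\bar k$. As usual, $\mu=[\varepsilon]-1$ and $\xi=\mu/\varphi^{-1}(\mu)$, so $A/\xi=O_C$.

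A *lattice* is a finite free $\mathbb Z_p$-module $T$ with a continuous $G_K$-action. We call it de Rham, semi-stable or crystalline if $T\otimes\mathbb Q$ is so. Its *weights* are the Hodge–Tate weights, normalized so that $\mathbb Z_p(-1)$ has weight 1.

A *BKF module* is a finite free $A$-module $M$ with a $\varphi$-semilinear isomorphism $M[1/\xi]\simeq M[1/\varphi(\xi)]$. For such an $M$ put $T=(M\otimes W(C^\flat))^{\varphi=1}$. Then $M[1/\mu]=T\otimes A[1/\mu]$. By Fargues' theorem, $M\mapsto (T,\ M\otimes B_{\rm dR}^+)$ is an equivalence with the category of pairs $(T,\Xi)$, where $T$ is a finite free $\mathbb Z_p$-module and $\Xi\subset T\otimes B_{\rm dR}$ is a $B^+_{\rm dR}$-lattice ([BMS] 4.26, 4.28).

For a de Rham lattice $T$, let $\mathfrak M(T)\subset T\otimes A[1/\mu]$ be the BKF module that corresponds to $\Xi=D_{\rm dR}(T)\otimes_KB_{\rm dR}^+$. The functor $\mathfrak M$ is additive but not exact. If the weights of $T$ lie in $[a,b]$, then $\Xi$ lies between $\mu^bT\otimes B^+_{\rm dR}$ and $\mu^aT\otimes B^+_{\rm dR}$. Hence
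$$\mu^b\,T\otimes A\ \subset\ \mathfrak M(T)\ \subset\ \mu^a\,T\otimes A.\tag{1.1.1}$$

**1.2.** *Models.* Give $\operatorname{Spec}O_K$ its canonical log structure. A *model* is an fs log scheme $Z$, proper and log smooth over $\operatorname{Spec}O_K$, of pure relative dimension, whose reduction mod $p$ is of Cartier type. By its dimension we mean the relative one. We allow the empty model. Semi-stable schemes with a horizontal normal crossings divisor are models. We say that $Z$ has *good reduction* if it is the pullback of a log scheme that is log smooth over $\operatorname{Spec}O_K$ with the trivial log structure.

Let $V(Z)\subset Z_{\bar K}$ be the locus where the log structure is trivial. Let $\omega^j_Z$ be the vector bundle of relative logarithmic $j$-forms on the *closed* fiber $Z_k$. Put
$$R\Gamma_{\text{ét}}(Z)=R\Gamma_{\text{ét}}(V(Z),\mathbb Z_p),\qquad R\Gamma_{\rm dR}(Z_k)=R\Gamma(Z_k,\omega_Z^\bullet).$$
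We regard the first complex, with its Galois action, as an object of the derived category of $p$-adic sheaves on $\operatorname{Spec}K$.

For fs log schemes, Cartier type is equivalent to being saturated ([Ts] II). Kato's chart theorem ([O] IV.3.3.1) therefore gives the following description. Étale locally at a closed point $x$ there is a strict étale map
$$Z\to \operatorname{Spec}\big(O_K[Q]/(q-\pi)\big)\times\mathbb A^s.\tag{1.2.1}$$
Here $\pi$ is a uniformizer, $Q$ is a sharp fs monoid, $q\in Q$ is nonzero, and $x$ maps to the vertex of the first factor. Since $Z$ is proper, these charts cover it.

It follows that $V(Z)$ is smooth and that $V(Z)\to Z_{\bar K}$ is an affine morphism. By Hochster's theorem, $Z_k$ is Cohen–Macaulay. The *strata* of $Z$ are the connected components of the loci in $Z_k$ where the log structure has constant rank. They are smooth over $k$, since in (1.2.1) the stratum through $x$ is the preimage of $\{\text{vertex}\}\times\mathbb A^s$.

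Below, tensor products of complexes are derived. Functors with values in complexes, and maps between them, are understood in the homotopy coherent sense, so they can be evaluated on diagrams.

**1.3.** *The rational period map.* Let $\mathcal Z$ be the category of log schemes over $O_{\bar K}$ that are finite disjoint unions of base changes of models over finite extensions of $K$. It contains the semi-stable pairs of [B2]. We denote a model and its base change by the same letter.

For a presheaf of complexes $F$ on $\mathcal Z$, let $F_{\rm h}$ be the h-sheaf on $\bar K$-varieties associated with its restriction to semi-stable pairs ([B2] 2.6). Hypercoverings by such pairs give, as in [B3] 2.6, a map
$$F(Z)\to R\Gamma(V(Z)_{\rm h},F_{\rm h})\tag{1.3.1}$$
that is natural in $Z$ and $F$. If $F=R\Gamma_{\text{ét}}(V(\cdot),\Lambda)$ for a torsion group $\Lambda$, then $F_{\rm h}$ is the constant sheaf $\Lambda$ and (1.3.1) is a quasi-isomorphism.

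Let $R\Gamma_{\rm crys}(Z)$ be the log crystalline cohomology of $Z\otimes O_{\bar K}/p$ over $A_{\rm crys}$, and let $\mathcal A_{\rm crys}$ be the associated h-sheaf. We use the following results of Beilinson.

(a) The map of h-sheaves $A_{\rm crys}/p\to\mathcal A_{\rm crys}\otimes\mathbb Z/p$ is a quasi-isomorphism ([B3] 2.3). So the $p$-adic completion of (1.3.1) is a map
$$\rho_{\rm crys}:R\Gamma_{\rm crys}(Z)\to R\Gamma_{\text{ét}}(Z)\otimes A_{\rm crys}.$$

(b) The map $\rho_{\rm crys}\otimes B_{\rm crys}$ is a Galois equivariant quasi-isomorphism ([B3] 2.6, 3.2).

(c) For models over $K$ there is a natural $G_K$-equivariant identification
$$R\Gamma_{\rm crys}(Z)\otimes B^+_{\rm st}\simeq R\Gamma_{\rm HK}(Z)\otimes_{K_0}B_{\rm st}^+,$$
where $G_K$ acts trivially on the Hyodo–Kato complex $R\Gamma_{\rm HK}(Z)$. For models with good reduction, and morphisms defined over the trivial log structure, the same holds with $B^+_{\rm crys}$ in place of $B_{\rm st}^+$ ([B3] 1.18, 3.3).

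(d) The Hodge–Tate weights of $H^*_{\text{ét}}(V(Z),\mathbb Q_p)$ lie in $[0,\dim Z]$ ([B2] 3.6).

**1.4.** *The period map over $A$.* For $Z\in\mathcal Z$, take the log prismatic cohomology of its $p$-adic completion relative to $(A,(\xi),O_C^\flat\smallsetminus\{0\})$. Let $R\Gamma_{\inf}(Z)$ be its pullback by the Frobenius of $A$. We use the following natural comparisons ([KY] Theorem 2; for (ii), [Ko] 5.5 and 6.3).

(i) $R\Gamma_{\inf}(Z)\otimes O_C$ is the log de Rham cohomology of $Z$ over $O_C$. In particular, $R\Gamma_{\inf}(Z)$ is a perfect $A$-complex, and for a model over $K$ one has $R\Gamma_{\inf}(Z)\otimes_A\bar k\simeq R\Gamma_{\rm dR}(Z_k)\otimes_k\bar k$.

(ii) $R\Gamma_{\inf}(Z)\otimes A_{\rm crys}\simeq R\Gamma_{\rm crys}(Z)$, compatibly with Frobenius.

(iii) The linearized Frobenius of $R\Gamma_{\inf}(Z)$ becomes a quasi-isomorphism after inverting $\varphi(\xi)$.

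(iv) $(R\Gamma_{\inf}(Z)\otimes C^\flat)^{\varphi=1}$ is, as an algebra, the Kummer étale cohomology of the analytic generic fiber with coefficients in $\mathbb F_p$.

**Proposition.** *There is a natural $\varphi$-equivariant map*
$$\rho_{\inf}:R\Gamma_{\inf}(Z)\to R\Gamma_{\text{ét}}(Z)\otimes A$$
*with $\rho_{\inf}\otimes A_{\rm crys}=\rho_{\rm crys}$. The map $\rho_{\inf}\otimes C^\flat$ has a natural right inverse.*

*Proof.* Let $\mathcal A_{\inf}$ be the h-sheaf associated with $R\Gamma_{\inf}$, and let $\mathcal C$ be the cone of $A\to\mathcal A_{\inf}$. By (ii) and 1.3(a), one has $\mathcal C\otimes_AA_{\rm crys}/p=0$. The ring $A_{\rm crys}/p$ is a nonzero free module over $A/(p,\xi^p)$. So $\mathcal C\otimes_AA/(p,\xi^p)=0$, and the $(p,\xi)$-adic completion of $R\Gamma(V(Z)_{\rm h},\mathcal A_{\inf})$ equals
$$\operatorname{holim}_r R\Gamma_{\text{ét}}\big(V(Z),A/(p^r,\xi^r)\big)=R\Gamma_{\text{ét}}(Z)\otimes A.$$
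Define $\rho_{\inf}$ as the completion of (1.3.1). For $A_{\rm crys}$-complexes the $p$-adic and $(p,\xi)$-adic completions agree. Hence $\rho_{\inf}\otimes A_{\rm crys}=\rho_{\rm crys}$.

The Kummer étale cohomology of $Z_{\bar K}$ with coefficients in $\mathbb F_p$ is $R\Gamma_{\text{ét}}(V(Z),\mathbb F_p)$ ([Il] §7). Pulling back to the analytic generic fiber and using (iv), we get a natural unital map
$$\sigma:R\Gamma_{\text{ét}}(V(Z),\mathbb F_p)\to R\Gamma_{\inf}(Z)\otimes C^\flat .$$
Its composition with $\rho_{\inf}$ is a natural map $R\Gamma_{\text{ét}}(V(Z),\mathbb F_p)\to R\Gamma_{\text{ét}}(V(Z),C^\flat)$, where $C^\flat$ is viewed as a discrete group. By (1.3.1), it is induced by a map of constant h-sheaves $\mathbb F_p\to C^\flat$. That map is unital, so it is the inclusion. Thus the $C^\flat$-linear extension of $\sigma$ is the required right inverse. ∎

## 2. Cells.

In this section $Z$ is a projective model over $K$ of dimension $d$.

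**2.1.** *Hypersurface sections.* The closed fiber is Cohen–Macaulay of pure dimension $d$. By Serre vanishing and duality, we can choose an embedding $Z\subset\mathbb P^N_{O_K}$ such that, for all $j$ and all $l\ge1$,
$$H^i(\omega^j_Z(l))=0\ \ (i>0),\qquad H^i(\omega_Z^j(-l))=0\ \ (i<d).\tag{2.1.1}$$
Fix one.

Let $Y$ be a model whose underlying scheme is closed in $\mathbb P^N_{O_K}$. A hypersurface $H\subset\mathbb P^N_{O_K}$ of positive degree is *transversal* to $Y$ if it cuts every stratum in a smooth divisor, possibly empty. Its equation can then be taken as one of the coordinates on $\mathbb A^s$ in (1.2.1), at any closed point of $Y\cap H$. So we get two new models:

- $Y\cap H$, with the induced log structure, of dimension one less;
- $Y\langle H\rangle$, which is $Y$ with $H$ added to the log structure.

One has $V(Y\langle H\rangle)=V(Y)\smallsetminus H$. Both operations preserve good reduction.

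**Lemma.** *A transversal hypersurface exists.*

*Proof.* The condition concerns only the reduction of the equation, so it suffices to find a form over $k$. The strata are finitely many disjoint smooth subvarieties $\Sigma\subset\mathbb P^N_k$. If $k$ is infinite, use Bertini's theorem. If $k$ is finite, the forms transversal to all strata have density $\prod_\Sigma\zeta_\Sigma(\dim\Sigma+1)^{-1}>0$ by [P] Theorem 1.3. ∎

Call a family $H_1,\dots,H_c$ transversal to $Y$ if each $H_i$ is transversal to $Y\langle H_1,\dots,H_{i-1}\rangle$. Equivalently, at each closed point the equations of the members through that point are part of a coordinate system on $\mathbb A^s$ in (1.2.1). So the condition does not depend on the order, and any $\dim Y+1$ members have empty intersection on $Y$. By the lemma, there are transversal families of any length.

**2.2.** *Étale cohomology of a cell.* Let $Y$ be as above, of dimension $m$, and let $D,E$ be a transversal pair of hypersurfaces. For a cohomology theory $F$ put
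$$F(Y;D,E)=\operatorname{fib}\big(F(Y\langle D\rangle)\to F((Y\cap E)\langle D\rangle)\big).$$

**Proposition.** *The complex $R\Gamma_{\text{ét}}(Y;D,E)$ has cohomology only in degree $m$, and that group is a finite free $\mathbb Z_p$-module.*

*Proof.* The complex is $\mathbb Z_p$-perfect, so it suffices to show that its reduction mod $p$ lies in degree $m$. Put $U=V(Y\langle D\rangle)$. The reduction is $R\Gamma(U,U\cap E;\mathbb F_p)$, which is the cohomology of a constructible sheaf on $U$. The variety $U$ is affine, being affine over $Y_{\bar K}\smallsetminus D$. By Artin's theorem there is no cohomology in degrees $>m$.

Let $j:U\to Y_{\bar K}$ be the embedding, and put $\mathcal F=Rj_*\mathbb F_p$. Étale locally along $E$, the map $j$ is the product of its restriction to $E$ with a line. By smooth base change, $\mathcal F|_E$ is the derived direct image of $\mathbb F_p$ from $U\cap E$. Hence
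$$R\Gamma(U,U\cap E;\mathbb F_p)=R\Gamma_c(Y_{\bar K}\smallsetminus E,\ \mathcal F).$$
Since $U$ is smooth, $\mathcal F[m]$ lies in perverse degrees $\ge0$. Since $Y_{\bar K}\smallsetminus E$ is affine, $R\Gamma_c$ is left exact for the perverse t-structure ([BBD] 4.1.2). So there is no cohomology in degrees $<m$. ∎

**2.3.** *Nakano vanishing.* Say that a model $Y\subset\mathbb P^N_{O_K}$ of dimension $m$ has *property* (N) if, for all $l\geq1$,
$$H^i(\omega_Y^j(l))=0\ \ (i+j>m),\qquad H^i(\omega^j_Y(-l))=0\ \ (i+j<m).$$
By (2.1.1), $Z$ has this property.

Let $H$ be a transversal hypersurface of degree $e$, and write $H$ also for $Y\cap H$. In the coordinates (1.2.1) one checks that the following sequences are exact:
$$0\to\omega_H^{j-1}(-e)\to\omega^j_Y|_H\to\omega_H^j\to0,\tag{2.3.1}$$
$$0\to\omega_Y^j\to\omega^j_{Y\langle H\rangle}\xrightarrow{\ \rm res\ }\omega_H^{j-1}\to0,\tag{2.3.2}$$
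$$0\to\omega^j_{Y\langle H\rangle}\to\omega_Y^j(e)\to\omega_H^j(e)\to0.\tag{2.3.3}$$
The next lemma is the classical argument for the weak Lefschetz theorem in Hodge cohomology.

**Lemma.** *If $Y$ has property* (N)*, then so does $Y\cap H$.*

*Proof.* Let $l\ge1$. Suppose first that $i+j<m-1$. The groups $H^i(\omega^j_Y(-l))$ and $H^{i+1}(\omega_Y^j(-l-e))$ vanish, so $H^i(\omega_Y^j(-l)|_H)=0$. By (2.3.1), $H^i(\omega_H^j(-l))$ embeds in $H^{i+1}(\omega_H^{j-1}(-l-e))$. This group vanishes by ascending induction on $j$.

Suppose now that $i+j>m-1$. The groups $H^i(\omega_Y^{j+1}(l+e))$ and $H^{i+1}(\omega_Y^{j+1}(l))$ vanish, so $H^i(\omega_Y^{j+1}(l+e)|_H)=0$. By (2.3.1), $H^i(\omega^j_H(l))$ is a quotient of $H^{i-1}(\omega_H^{j+1}(l+e))$. This group vanishes by descending induction on $j$. ∎

**2.4.** *De Rham cohomology of a cell.* Let $Y,D,E$ be as in 2.2.

**Proposition.** *If $Y$ has property* (N)*, then $R\Gamma_{\rm dR}(Y_k;D,E)$ has cohomology only in degree $m$.*

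*Proof.* By 2.3, the models $Y\cap D$, $Y\cap E$ and $Y\cap D\cap E$ have property (N). Our complex is $R\Gamma(\kappa^\bullet)$, where $\kappa^j$ is the kernel of the surjection $\omega^j_{Y\langle D\rangle}\to\omega^j_{(Y\cap E)\langle D\rangle}$. It suffices to prove that $H^i(\kappa^j)=0$ for $i+j\ne m$.

By (2.3.3) and (N), one has $H^i(\omega^j_{Y\langle D\rangle})=0$ for $i+j>m$. Likewise $H^{i}(\omega^j_{(Y\cap E)\langle D\rangle})=0$ for $i+j>m-1$. Hence $H^i(\kappa^j)=0$ for $i+j>m$.

Let $\lambda_Y^j$ be the kernel of $\omega_Y^j\to\omega^j_{Y\cap E}$, and let $e=\deg E$. By (2.3.1), $\lambda_Y^j$ is an extension of $\omega^{j-1}_{Y\cap E}(-e)$ by $\omega^j_Y(-e)$. So $H^i(\lambda^j_Y)=0$ for $i+j<m$. Likewise $H^i(\lambda^{j-1}_{Y\cap D})=0$ for $i+j-1<m-1$. By (2.3.2), $\kappa^j$ is an extension of $\lambda_{Y\cap D}^{j-1}$ by $\lambda_Y^j$. Hence $H^i(\kappa^j)=0$ for $i+j<m$. ∎

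**2.5.** *Two flags.* Choose a family $D_1,\dots,D_{d+1},E_1,\dots,E_{d+1}$ transversal to $Z$. Put
$$Y_b=Z\cap E_1\cap\dots\cap E_b,\qquad W_{a,b}=Y_b\cap D_1\cap\dots\cap D_a .$$
The model $W_{a,b}$ has dimension $d-a-b$, and it is empty if $a+b>d$. It has property (N) by 2.3.

Let $F$ be a cohomology theory on models with $F(\emptyset)=0$. For $0\le a,b\le d+1$, let $F(a,b)$ be the total fiber of the cube
$$J\mapsto F\big(Y_b\langle D_i:i\in J\rangle\big),\qquad J\subset\{1,\dots,a\}.$$
There are commuting maps $F(a+1,b)\to F(a,b)\to F(a,b+1)$. One has $F(0,0)=F(Z)$ and $F(a,d+1)=0$.

For $a\le d$, let $F'(a,b)$ be the cone of $F(a+1,b)\to F(a,b)$. It is the total fiber of the same cube with $D_{a+1}$ added to the log structure at every vertex. For $0\le a,b\le d$ put
$$P_F(a,b)=\operatorname{fib}\big(F'(a,b)\to F'(a,b+1)\big).$$
These constructions use only pullback maps, so they are functorial in $F$. We write $P_{\text{ét}}$, $P_{\inf}$, $P_{\rm HK}$ for the theories of §1.

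**Proposition.** *Let $F$ be $R\Gamma_{\text{ét}}$ or $R\Gamma_{\inf}$. Then $F(d+1,b)=0$ for all $b$. The complex $P_F(a,b)$ has cohomology only in degree $d+a-b$, and that group is finite free over $\mathbb Z_p$, respectively $A$. Moreover,*
$$P_{\text{ét}}(a,b)\simeq R\Gamma_{\text{ét}}(W_{a,b};D_{a+1},E_{b+1})(-a)[-2a].\tag{2.5.1}$$

*Proof.* Let $F=R\Gamma_{\text{ét}}$. By Mayer–Vietoris, $F(a,b)$ is the cohomology of $V(Y_b)$ with supports in $V(W_{a,b})$. So $F(d+1,b)=0$. In the same way, purity gives
$$F'(a,b)=R\Gamma_{\text{ét}}(W_{a,b}\langle D_{a+1}\rangle)(-a)[-2a].$$
Purity commutes with restriction to the transversal divisor $E_{b+1}$, which gives (2.5.1). Now apply 2.2, noting that $(d-a-b)+2a=d+a-b$.

Next let $F$ be the de Rham cohomology of the closed fiber. By (2.3.2), the fiber of $\omega_Y^\bullet\to\omega^\bullet_{Y\langle H\rangle}$ is $\omega_H^\bullet[-2]$. Residues commute with transversal restriction and with adding a transversal divisor to the log structure. Taking residues along $D_1,\dots,D_a$, we get $F(a,b)=F(W_{a,b})[-2a]$ and
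$$P_F(a,b)=F(W_{a,b};D_{a+1},E_{b+1})[-2a].$$
So $F(d+1,b)=0$, and by 2.4 the complex $P_F(a,b)$ lies in degree $d+a-b$.

Finally let $F=R\Gamma_{\inf}$. By 1.4(i), the complexes in question are perfect over the local ring $A$, and their reductions to $\bar k$ are the ones just computed. A perfect complex over a local ring whose reduction lies in a single degree is a finite free module placed in that degree. ∎

## 3. The integral Fontaine–Jannsen conjecture.

**3.1. Theorem.** *Let $Z$ be a projective model over $K$ of dimension $d$, and let $V=V(Z)$. There is a complex of lattices $T^\bullet$ in degrees $[0,2d]$ with the following properties.*

(i) *There is a Galois equivariant quasi-isomorphism $R\Gamma_{\text{ét}}(V,\mathbb Z_p)\simeq T^\bullet$.*

(ii) *The lattice $T^n$ is semi-stable with weights in $I_n=[\max(0,n-d),\min(n,d)]$. It is crystalline if $Z$ has good reduction.*

(iii) *There are $\varphi$-equivariant quasi-isomorphisms*
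$$R\Gamma_{\inf}(Z)\simeq\mathfrak M(T^\bullet),\qquad R\Gamma_{\rm crys}(Z)\simeq\mathfrak M(T^\bullet)\otimes_AA_{\rm crys}.$$
*Together with* (i)*, they identify $\rho_{\inf}$ with the inclusion $\mathfrak M(T^\bullet)\subset T^\bullet\otimes A$, and $\rho_{\rm crys}$ with its extension of scalars.*

*Proof.* (a) *The filtration.* Let $F$ be $R\Gamma_{\text{ét}}$, $R\Gamma_{\text{ét}}\otimes A$ or $R\Gamma_{\inf}$. For $0\le a\le d+1$ and $-1\le b\le d$ put
$$\Phi(a,b)=\operatorname{fib}\big(F(a,0)\to F(a,b+1)\big).$$
This is a bifiltration of $\Phi(0,d)=F(Z)$, decreasing in $a$ and increasing in $b$. One has $\Phi(a,-1)=0$, and $\Phi(d+1,b)=0$ by 2.5. The cone of $\Phi(a,b-1)\to\Phi(a,b)$ is the fiber of $F(a,b)\to F(a,b+1)$. So the bigraded pieces are the $P_F(a,b)$.

Form the total filtration
$$\mathrm{Fil}^nF(Z)=\operatorname{hocolim}_{\,d+a-b\ge n}\Phi(a,b).$$
It is finite and functorial in $F$, and
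$$\mathrm{gr}^nF(Z)=\bigoplus_{d+a-b=n}P_F(a,b).$$
By 2.5, $\mathrm{gr}^n$ has cohomology only in degree $n$. A finitely filtered complex with this property is naturally quasi-isomorphic to the complex with terms $H^n(\mathrm{gr}^n)$ and with the connecting maps as differentials ([BBD] 3.1.8).

For $n=d+a-b$ put $T^{a,b}=H^nP_{\text{ét}}(a,b)$ and $M^{a,b}=H^nP_{\inf}(a,b)$. We obtain complexes of finite free modules with terms
$$T^n=\bigoplus_{d+a-b=n}T^{a,b},\qquad M^n=\bigoplus_{d+a-b=n}M^{a,b},$$
which represent $R\Gamma_{\text{ét}}(Z)$ and $R\Gamma_{\inf}(Z)$. This proves (i).

The map $\rho_{\inf}$ is represented by a map of complexes $M^\bullet\to T^\bullet\otimes A$. In each degree it is the sum of the maps $\rho:M^{a,b}\to T^{a,b}\otimes A$. From now on fix $(a,b)$, and write $M=M^{a,b}$ and $T=T^{a,b}$.

(b) *Semi-stability.* Put $H=H^nP_{\rm HK}(a,b)$. This is a $K_0$-vector space with trivial Galois action. Applying 1.3(b),(c) to the diagram that defines $P_F(a,b)$, we get
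$$M\otimes B_{\rm st}^+=H\otimes_{K_0}B^+_{\rm st},\qquad \rho:H\otimes_{K_0}B_{\rm st}\xrightarrow{\ \sim\ }T\otimes B_{\rm st},\tag{3.1.1}$$
and the second map is $G_K$-equivariant. So $T$ is semi-stable, $\rho(H)=D_{\rm st}(T)$, and $M$ and $T$ have the same rank.

If $Z$ has good reduction, the whole diagram is defined over the trivial log structure. Then (3.1.1) holds with $B_{\rm crys}$ in place of $B_{\rm st}$, so $T$ is crystalline.

(c) *The weights.* By (2.5.1), $T(a)\otimes\mathbb Q$ is an extension of subquotients of the étale cohomology of two models of dimension $\le d-a-b$. By 1.3(d), its weights lie in $[0,d-a-b]$. So the weights of $T$ lie in $[a,d-b]$. Since $a,b\ge0$ and $n=d+a-b$, one has $a\ge\max(0,n-d)$ and $d-b\le\min(n,d)$. This proves (ii).

(d) *The integral structure.* By 1.4(iii), $M$ is a BKF module. The map $\rho:M\to T\otimes A$ is a morphism of BKF modules. By the proposition in 1.4, $\rho\otimes C^\flat$ is surjective. The ranks are equal, so it is bijective, and therefore so is $\rho\otimes W(C^\flat)$.

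Thus $\rho$ identifies $(M\otimes W(C^\flat))^{\varphi=1}$ with $T$. By 1.1, it embeds $M$ in $T\otimes A[1/\mu]$ as the BKF module of the pair $(T,\Xi)$, where $\Xi=\rho(M\otimes B_{\rm dR}^+)$. Extend scalars in (3.1.1) along a $G_K$-equivariant embedding $B^+_{\rm st}\subset B^+_{\rm dR}$. This gives
$$\Xi=D_{\rm st}(T)\otimes_{K_0}B^+_{\rm dR}=D_{\rm dR}(T)\otimes_KB_{\rm dR}^+ .$$
Hence $\rho$ is an isomorphism of $M$ onto $\mathfrak M(T)$.

So $M^\bullet\to T^\bullet\otimes A$ is an isomorphism onto the subcomplex $\mathfrak M(T^\bullet)$. Tensoring with $A_{\rm crys}$ and using 1.4 completes the proof of (iii). ∎

*Remarks.* (i) The intervals $I_n$ are optimal. The group $H^n_{\text{ét}}(V,\mathbb Q_p)$ is a subquotient of $T^n\otimes\mathbb Q$, and for an abelian variety of dimension $d$ it has every integer of $I_n$ as a weight.

(ii) By (1.1.1), the subcomplex $\mathfrak M(T^\bullet)$ lies in degree $n$ between $\mu^{\min(n,d)}T^n\otimes A$ and $\mu^{\max(0,n-d)}T^n\otimes A$. In particular, $\rho_{\rm crys}$ has an inverse up to $\mu^d$ without inverting $p$, as is known for semi-stable pairs from [Bh].

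(iii) The complex $T^\bullet$ depends on the flags. Since $\mathfrak M$ is not exact, it carries more information than its quasi-isomorphism class. This is consistent with the examples of [BMS] §2, where crystalline cohomology has torsion that étale cohomology does not see.

**3.2.** *Torsion cohomology.* Call a finite $G_K$-module *torsion semi-stable with weights in $I$* if it is isomorphic to $\Lambda/\Lambda'$, where $\Lambda'\subset\Lambda$ are stable lattices in one semi-stable representation with weights in $I$. Define *torsion crystalline* in the same way. Both classes are closed under subquotients.

**Corollary.** *In the situation of 3.1, for all $n$ and $r$, the modules $H^n_{\text{ét}}(V,\mathbb Z/p^r)$ and $H^n_{\text{ét},c}(V,\mathbb Z/p^r)$ are torsion semi-stable with weights in $I_n$. The torsion subgroup of $H^n_{\text{ét}}(V,\mathbb Z_p)$ is torsion semi-stable with weights in $I_{n-1}\cap I_n$. If $Z$ has good reduction, all these modules are torsion crystalline with the same weights.*

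*Proof.* Let $\partial$ be the differential of $T^\bullet$. Then $H^n_{\text{ét}}(V,\mathbb Z/p^r)=H^n(T^\bullet/p^r)=\Lambda/\Lambda'$, where
$$\Lambda=\{x\in T^n:\partial x\in p^rT^{n+1}\},\qquad \Lambda'=p^rT^n+\partial T^{n-1}.$$
Both are lattices in $T^n\otimes\mathbb Q$.

By Poincaré duality, $R\Gamma_{\text{ét},c}(V,\mathbb Z_p)$ is represented by the complex with terms $(T^{2d-n})^\vee(-d)$. These have weights in $d-I_{2d-n}=I_n$, so the same argument applies.

The torsion subgroup of $H^n(T^\bullet)$ is $(T^n\cap\mathbb Q\,\partial T^{n-1})/\partial T^{n-1}$. The representation $\mathbb Q\,\partial T^{n-1}$ is a quotient of $T^{n-1}\otimes\mathbb Q$ and a subobject of $T^n\otimes\mathbb Q$, so its weights lie in $I_{n-1}\cap I_n$. ∎

*Remark.* Results on torsion semi-stable representations now apply to étale cohomology. For instance, for $p>2$ the ramification bounds of Caruso and Liu [CL] hold for $H^n_{\text{ét}}(V,\mathbb Z/p^r)$ for all $n$, $r$ and $K$. A statement about semisimplifications cannot give such bounds, because wild inertia acts trivially on a semisimple mod $p$ representation. For $r=1$ and smooth proper $Z$, bounds were obtained by Čoupek [Č] by another method.

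**3.3.** *The potentially semi-stable case.* Every finite Galois module of $p$-power order is a quotient of a lattice with finite monodromy. So a torsion version of $C_{\rm pst}$ has content only if it specifies the field over which the lattice becomes semi-stable.

**Corollary.** *Let $X$ be a smooth $K$-variety of pure dimension $d$, and let $L/K$ be a finite Galois extension. Let $Z$ be a projective model over $L$ of dimension $d$, and let $U\subset Z_L$ be the locus where the log structure is trivial. Suppose there is a proper generically finite map $U\to X_L$ of degree prime to $p$. Then $H^n_{\text{ét}}(X_{\bar K},\mathbb Z/p^r)$ is a quotient of two lattices in a representation of $G_K$ that is semi-stable over $L$ and has weights in $I_n$.*

*Proof.* Denote the module by $N$. The trace map shows that $N$ embeds $G_L$-equivariantly in $H^n_{\text{ét}}(V(Z),\mathbb Z/p^r)$. By 3.2, $N|_{G_L}=\Lambda/\Lambda'$ for semi-stable $G_L$-lattices with weights in $I_n$. Then $N$ embeds in
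$$\operatorname{Ind}_{G_L}^{G_K}N=\operatorname{Ind}\Lambda/\operatorname{Ind}\Lambda'.$$
The restriction of $\operatorname{Ind}\Lambda$ to $G_L$ is a sum of conjugates of $\Lambda$, so it is semi-stable with weights in $I_n$. ∎

**3.4.** Projectivity was used throughout §2, and the rational theorem of [B3] does not need it. For a proper model that is not projective, the argument gives the torsion statement only when 3.3 applies.

*Question.* Do 3.1 and 3.2 hold for every proper model, and for proper semi-stable formal schemes?

## Index of notation.

$A$, $\mu$, $\xi$, $\mathfrak M(T)$ 1.1; $V(Z)$, $\omega_Z^j$, $R\Gamma_{\text{ét}}(Z)$, $R\Gamma_{\rm dR}(Z_k)$ 1.2; $\mathcal Z$, $F_{\rm h}$, $R\Gamma_{\rm crys}$, $R\Gamma_{\rm HK}$, $\rho_{\rm crys}$ 1.3; $R\Gamma_{\inf}$, $\rho_{\inf}$ 1.4; $Y\langle H\rangle$ 2.1; $F(Y;D,E)$ 2.2; (N) 2.3; $Y_b$, $W_{a,b}$, $F(a,b)$, $P_F(a,b)$ 2.5; $I_n$, $T^\bullet$ 3.1.
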